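\documentclass{article}
\usepackage[a4paper,total={7in,10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\mt}{\mathbb{T}^2}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mpp}{\mathcal{P}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\wsto}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{$\Gamma$-convergence of the Oseen--Frank model of cholesterics to a theory of layers, and the Frank--Pryce structure of droplets}
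\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cholesteric sample usually contains many turns of its helix. Following de Gennes and Lubensky, it is then described as a smectic whose layers are the turns. We prove this description from the three-dimensional Oseen--Frank energy, for arbitrary positive Frank constants and with no ansatz on the director. The main tool is a geometric rigidity estimate for helices. As the pitch tends to zero, configurations of bounded energy converge to families of parallel surfaces. In a convex domain the $\Gamma$-limit is an explicit curvature energy, unless the surfaces are concentric spheres, in which case additional energy concentrates on a curve from their centre to the boundary. A simply connected droplet with connected boundary and tangential anchoring has bounded minimal energy if and only if it is a ball, and its minimisers then have the concentric layers and line defect proposed by Frank and Pryce. In a thick planar cell the $\Gamma$-limit is the nonlinear smectic energy, with compression modulus $K_{22}q^2$ and bending modulus $\frac38K_{33}$.
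\end{abstract}

\section{Introduction}
\subsection{Motivation}

A small amount of chiral dopant turns a nematic liquid crystal into a cholesteric, whose director rotates about a fixed axis with some wavenumber $q$. Taylor \cite{taylor} derived the Oseen--Frank energy of such a mixture from a molecular mean-field model, and found $q$ to be proportional to the dopant concentration. In that derivation the concentration is inversely proportional to the size of the sample, so the sample holds a bounded number of turns.

Many samples hold hundreds of turns. What one then observes is the arrangement of the turns into layers, which bend, compress and form defects. The purpose of this work is to derive the elasticity of these layers from the Oseen--Frank energy, and to deduce the structure of a cholesteric droplet.

\subsection{Cholesterics as layered media}

The coarse-grained theory of de Gennes and Lubensky \cite{dGP,lubensky} assigns to layers $\{z+U(x)=\text{const}\}$ the energy of a smectic. With the nonlinear strain required by rotational invariance \cite{GP,RL}, its density is
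\begin{equation}\label{eqSmectic}
\frac B2\Big(\partial_zU+\frac12|\nabla'U|^2\Big)^2+\frac K2(\Delta'U)^2,\qquad B=K_{22}q^2,\quad K=\frac38K_{33},
\end{equation}
where primes denote derivatives along the undeformed layers. The known derivations linearise about a helix or assume a slowly modulated helix. The outcome can depend on the ansatz: the one in the preprint version of \cite{RL} gives $K=\frac12K_{33}$ when the Frank constants are equal.

The best known layered texture occurs in a spherical droplet whose surface keeps the director tangential. The layers are concentric spheres, crossed by a line defect that runs from the centre to the surface. This picture was proposed by Frank and Pryce to explain the spherulites of Robinson, Ward and Beevers \cite{RWB}, and it is seen in simulations \cite{sec}.

\subsection{Earlier rigorous work}

Bedford \cite{bedford} identified global minimisers in a cell at long pitch. Golovaty, Novack and Sternberg \cite{GNS} studied a one-dimensional model with a dominant twist constant, including a regime of vanishing pitch. Director fields with exactly constant distortion were classified by Virga \cite{virga}; see also \cite{dSE}. We know of no earlier compactness theorem or $\Gamma$-limit for the three-dimensional energy at short pitch, nor of a proof that minimisers in a droplet are layered.

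Our strategy follows the derivation of plate theories by Friesecke, James and M\"uller \cite{FJM1,FJM2}, with helices in place of rigid motions. The energy carried by the line defect is analogous to the minimal connection in the relaxed energy of Bethuel, Brezis and Coron \cite{BBC}. The limiting configurations solve the eikonal equation, and our treatment of them draws on \cite{CC,ignat,JOP}.

\subsection{Outline of the paper and main results}

Section \ref{secModel} introduces the energy $\mf_q$ and the notion of convergence. Section \ref{secExpansion} computes the energy of a modulated helix with suitable correctors, which predicts the limit and later provides the recovery sequences.

Section \ref{secGamma} begins with the rigidity estimate, Theorem \ref{thmRigidity}. On the scale of the pitch, the squared $H^1$ distance from a director field to the nearest helix is bounded linearly by the nearby energy, up to an exponentially small boundary term. We deduce that sequences of bounded energy have a limiting helical axis $N$, which is the unit normal to a family of parallel surfaces. Theorem \ref{thmGamma} shows that in a convex domain the $\Gamma$-limit as $q\to\infty$ is
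\begin{equation}\label{eqLimit}
\mf_\infty(N)=\frac{K_{33}}{16}\int_\Omega(\dv N)^2+2|\nabla N|^2\,dx,
\end{equation}
with a single exception. If the surfaces are spheres centred at a point $a\in\Omega$, there is an extra cost comparable to $\dist(a,\partial\Omega)$.

Section \ref{secDroplet} treats droplets (Theorem \ref{thmDroplet}). The minimal energy diverges as $q\to\infty$ unless the droplet is a ball. In a ball it stays bounded, the layers converge to concentric spheres, and energy concentrates on a rectifiable curve from the centre to the surface.

In these limits the layers are incompressible. Section \ref{secCell} treats a thick planar cell, where compression and bending compete, and obtains \eqref{eqSmectic} as a $\Gamma$-limit (Theorem \ref{thmCell}). The facts that we need about the eikonal equation are proved in Appendix \ref{appEikonal}.

\section{The model}\label{secModel}

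Fix $K_{11},K_{22},K_{33}>0$. For an open set $\Omega\subset\R^3$, a field $n\in H^1(\Omega;\sph)$ and $q>0$, let
\[
W_q=\frac{K_{11}}2(\dv n)^2+\frac{K_{22}}2(n\cdot\curl n+q)^2+\frac{K_{33}}2|n\times\curl n|^2,\qquad \mf_q(n)=\int_\Omega W_q\,dx.
\]
Up to additive and multiplicative constants this is the limit energy of \cite{taylor}, where $q$ is proportional to the rescaled dopant concentration $\rho_0$. As there, we omit the saddle-splay term. On a simply connected domain nothing is lost by using vectors rather than line fields, since every $H^1$ map of the form $n\otimes n$ has a representative $n\in H^1$ \cite{BZ}.

We write $(\nabla n)_{ij}=\partial_jn_i$ and
\[
b=(n\cdot\nabla)n=-n\times\curl n,\qquad \tau=\curl n+qn .
\]
Then $n\cdot\tau=n\cdot\curl n+q$ and $n\times\tau=-b$, so $W_q$ is comparable to $(\dv n)^2+|\tau|^2$. It vanishes on the \emph{helices}
\[
h(x)=\cos(qN\cdot x)f_1+\sin(qN\cdot x)f_2,
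\]
where $(f_1,f_2,N)$ is a constant right-handed orthonormal frame. We call $N$ the axis of $h$. Note that $\partial_jh=qN_jN\times h$, and that $h\otimes h$ has mean $\frac12(I-N\otimes N)$. It is therefore natural to study the weak limit of the Q-tensor.

\begin{definition}
Let $\ma$ be the set of $N\in H^1(\Omega;\sph)$ of the form $N=\nabla\varphi$. We say that $n_q$ \emph{converges to the layers} $N$ if
\[
n_q\otimes n_q\wsto\tfrac12(I-N\otimes N)\quad\text{in }L^\infty(\Omega).
\]
\end{definition}

For $N\in\ma$ the matrix $A=\nabla N$ is symmetric and $AN=0$. Let $\langle\cdot\rangle$ denote the average over unit vectors $\xi\perp N$. Then
\begin{equation}\label{eqAverage}
\big\langle(\xi\cdot A\xi)^2\big\rangle=\tfrac18\big((\tr A)^2+2|A|^2\big),
\end{equation}
so the density in \eqref{eqLimit} is $\frac12K_{33}\langle(\xi\cdot A\xi)^2\rangle$.

Constants $c,C$ may change from line to line and never depend on $q$. The constants $c_*,C_*>0$ depend only on the Frank constants. We do not relabel subsequences.

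\section{Two-scale expansion}\label{secExpansion}

Let $\varphi$ be smooth with $\frac12\le|\nabla\varphi|\le2$. Put $N=\nabla\varphi/|\nabla\varphi|$ and complete it to a smooth right-handed orthonormal frame $(f_1,f_2,N)$. Define
\[
A=\nabla N,\qquad\alpha_j=f_2\cdot\partial_jf_1,\qquad\Lambda=|A|+|\alpha|,\qquad\gamma=q(|\nabla\varphi|-1)+\alpha\cdot N,
\]
and consider the director
\begin{equation}\label{eqAnsatz}
n=\frac{t+v/q}{|t+v/q|},\qquad t=\cos(q\varphi)f_1+\sin(q\varphi)f_2,\qquad v=-\tfrac12(t\cdot At)\,N\times t-(\alpha\cdot t)N.
\end{equation}

\begin{lemma}\label{lemAnsatz}
Wherever $\Lambda\le Cq$,
\[
\dv n=O(\mathcal E),\qquad n\cdot\tau=-\gamma+O(\mathcal E),\qquad|b|=|t\cdot At|+O(\mathcal E),
\]
where $\mathcal E=q^{-1}\big(|\nabla A|+|\nabla\alpha|+\Lambda^2\big)+\Lambda\big||\nabla\varphi|-1\big|+|AN|$.
\end{lemma}

\begin{proof}
Let $m=N\times t$, and let subscripts denote components in the frame $(t,m,N)$. Since $N$ is parallel to a gradient, $A_{tm}=A_{mt}$. From $\partial_jt=(q\partial_j\varphi+\alpha_j)m-(t\cdot\partial_jN)N$ we get
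\[
\dv t=\alpha_m-t\cdot AN,\qquad\curl t+qt=-(\gamma+A_{tm})t+A_{tt}m+\alpha_tN.
\]
Write $v=am+wN$ with $a=-\frac12A_{tt}$ and $w=-\alpha_t$. Regard these as functions of $x$ and of $\theta=q\varphi$, and denote $\partial_\theta$ by a prime. Then $a'=-A_{tm}$ and $w'=-\alpha_m$. Up to errors $O(\mathcal E)$,
\[
\dv(v/q)=w',\qquad\curl(v/q)+v=N\times v'+v=-a't+wN.
\]
Adding, we find $\dv(t+v/q)=O(\mathcal E)$ and $(\curl+q)(t+v/q)=-\gamma t+A_{tt}m+O(\mathcal E)$. Finally $v\perp t$, so the normalising factor is $1+O(\Lambda^2/q^2)$ and has gradient $O(\mathcal E)$. Since $n=t+O(\Lambda/q)$, the claim follows.
\end{proof}

\begin{remark}
The corrector $v$ removes the splay and the oscillating part of the twist. What remains is $\frac12K_{22}\gamma^2+\frac12K_{33}(t\cdot At)^2$, whose average over $\theta$ leads to \eqref{eqSmectic} and \eqref{eqLimit}. Without $v$, the term $A_{tm}^2$ survives and raises $\frac38$ to $\frac12$ in the one-constant case. The main task is to show that no other configuration does better.
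\end{remark}

\section{$\Gamma$-convergence}\label{secGamma}
\subsection{Preliminary results}

In the next two lemmas $q=1$ and $z=x_3$. Let $h_0=(\cos z,\sin z,0)$ and $m=e_3\times h_0$. The helices form the orbit of $h_0$ under $h\mapsto Rh(R^T\cdot)$, $R\in SO(3)$. Differentiating at $R=I$ shows that the tangent space at $h_0$ consists of the fields
\begin{equation}\label{eqTangent}
(a_0+p\cdot x)m-(p\cdot h_0)e_3,\qquad a_0\in\R,\quad p\perp e_3 .
\end{equation}
Helices are analytic, so they form a compact three-dimensional manifold embedded in $L^2$ of any ball. In particular, for any two helices,
\begin{equation}\label{eqEquiv}
\|h-h'\|_{L^2(B_4(x))}\le C\|h-h'\|_{L^2(B_1(x))}.
\end{equation}

Part (i) of the next lemma is a case of the classification in \cite{virga}. We include the short proof.

\begin{lemma}\label{lemExact}
Let $v$ solve $\dv v=0$, $\curl v=-v$ in a ball.
\begin{enumerate}
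\item[(i)] If $|v|=1$, then $v$ is a helix.
\item[(ii)] If $v\cdot h_0=0$, then $v$ has the form \eqref{eqTangent}.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Delta v=-v$, the field $v$ is smooth.

(i) We have $(v\cdot\nabla)v=-v\times\curl v=0$. Taking the divergence gives $\tr(\nabla v)^2=0$. So $\nabla v$ annihilates $v$ and acts nilpotently on $v^\perp$. As $\curl v=-v$, it follows that $\nabla v=M\otimes N$ with $M=N\times v$, for a smooth unit field $N\perp v$.

Write this as $dv=M\omega$, with $\omega=N\cdot dx$. Then $0=dM\wedge\omega+M\,d\omega$, and hence $d\omega=0$ and $(N\cdot dM)\wedge\omega=0$. The first relation says that $\nabla N$ is symmetric. Also $v\cdot dN=-N\cdot dv=0$ and $N\cdot dN=0$, so $\nabla N=\lambda M\otimes M$ for a scalar $\lambda$. The second relation now gives $\lambda=0$. Thus $N$ is constant and $\partial_jv=N_jN\times v$.

(ii) Write $v=am+we_3$, $D_h=h_0\cdot\nabla$ and $D_m=m\cdot\nabla$. The equations become
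\[
D_ma+w_z=0,\qquad a_z=D_mw,\qquad D_hw=0,\qquad D_ha+w=0.
\]
We have $[\partial_z,D_h]=D_m$ and $[D_h,D_m]=0$. Differentiating the third equation in $z$ gives
\[
0=D_mw+D_hw_z=D_mw-D_mD_ha=2D_mw.
\]
So $w=w(z)$ and $a=a(x_1,x_2)$. The last equation reads $h_0(z)\cdot\nabla a=-w(z)$. Since $h_0$ rotates with $z$, this forces $\nabla a$ to be constant.
\end{proof}

Let $J(x,r)=\min_h\int_{B_r(x)}|n-h|^2$, the minimum being over helices.

\begin{lemma}\label{lemImprove}
For each $\delta>0$ there is $C_\delta$ such that $J(x,3)\le C_\delta\int_{B_4(x)}W_1+\delta J(x,4)$ for every $n\in H^1(B_4(x);\sph)$.
\end{lemma}

\begin{proof}
Take $x=0$, and suppose that $n_k$ violates the inequality with $C_\delta=k$. Since $J$ is bounded, the energies tend to zero. By the interior estimate for the div--curl system, a subsequence converges in $L^2_{\rm loc}$, and hence in $L^2(B_4)$. The limit is a helix by Lemma \ref{lemExact}(i). So $\sigma_k^2:=J_k(0,4)\to0$.

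After rotating $n_k$, we may assume that $h_0$ attains $J_k(0,4)$. The fields $v_k=(n_k-h_0)/\sigma_k$ have norm one in $L^2(B_4)$, and $\dv v_k$ and $\curl v_k+v_k$ tend to zero in $L^2(B_4)$. So a subsequence converges in $L^2(B_3)$ to a solution $v$. As $2h_0\cdot v_k=-\sigma_k|v_k|^2\to0$ in $L^1$, we have $v\cdot h_0=0$. By Lemma \ref{lemExact}(ii) there are helices equal to $h_0+\sigma_kv+O(\sigma_k^2)$ on $B_3$. Hence $J_k(0,3)=o(\sigma_k^2)$, which contradicts $J_k(0,3)>\delta\sigma_k^2$.
\end{proof}

We return to general $q$. Let $k_q(x)=q^3e^{-q|x|}/8\pi$, which has integral one, and set
\[
D(x)=\int_\Omega k_q(x-y)W_q(y)\,dy+q^2e^{-q\dist(x,\partial\Omega)} .
\]
The last term is absent if $\Omega=\R^3$. Observe that
\begin{equation}\label{eqHarnack}
D(x)\le e^{q|x-y|}D(y).
\end{equation}

\begin{theorem}[Rigidity of helices]\label{thmRigidity}
Let $n\in H^1_{\rm loc}(\Omega;\sph)$, and let $x\in\Omega$ satisfy $\dist(x,\partial\Omega)\ge5/q$. There is a helix $h_x$ such that
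\[
q^3\int_{B_{2/q}(x)}q^2|n-h_x|^2+|\nabla(n-h_x)|^2\,dy\le CD(x),
\]
where $C$ depends only on the Frank constants.
\end{theorem}

\begin{proof}
By scaling we take $q=1$ and $x=0$. Any ball $B_4(y)$ is covered by a fixed number of balls $B_3(y')$ with $|y'-y|\le2$, and each of these contains $B_1(y)$. Comparing their optimal helices on $B_1(y)$ and using \eqref{eqEquiv}, we get $J(y,4)\le C\sup_{|y'-y|\le2}J(y',3)$. Lemma \ref{lemImprove} with $\delta$ small then gives
\[
J(y,3)\le C\int_{B_4(y)}W_1+e^{-2}\sup_{|y'-y|\le2}J(y',3)\qquad\text{if }B_5(y)\subset\Omega.
\]
We iterate $l$ times, where $2l+3\le\dist(0,\partial\Omega)$. As $J$ is bounded,
\[
J(0,3)\le C\sum_{j<l}e^{-2j}\int_{B_{4+2j}}W_1+Ce^{-2l}.
\]
Taking $l$ as large as possible gives $J(0,3)\le CD(0)$. The gradient bound follows from the interior div--curl estimate for $n-h_x$.
\end{proof}

We now extract the coarse-grained variables. Choose a radial function $\vartheta\in C_c^\infty(B_1)$ with
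\[
\int\vartheta=\int\vartheta\cos x_3=1,\qquad\int\vartheta\cos2x_3=0.
\]
This is possible because $1$, $\frac{\sin r}r$ and $\frac{\sin2r}{2r}$ are linearly independent. With $\vartheta_q=q^3\vartheta(q\,\cdot)$, let
\[
\bar n=n*\vartheta_q,\qquad P=I-2(n\otimes n)*\vartheta_q .
\]
For a helix with axis $N$, these equal the helix itself and $N\otimes N$. So, if $N_x$ is the axis of $h_x$, Theorem \ref{thmRigidity} gives
\begin{equation}\label{eqPointwise}
|\nabla P(x)|^2+q^2|P(x)-N_x\otimes N_x|^2+q^2|\bar n(x)-h_x(x)|^2\le CD(x).
\end{equation}
Let $\mpp=\{N\otimes N:N\in\sph\}$, and define $\Xi\ge0$ by
\[
\Xi^2=|\nabla P|^2+q^2\dist^2(P,\mpp)+q^2|Pn|^2+\sum_j|\partial_jn-q(Pe_j)\times n|^2 .
\]
This vanishes for a helix. Comparing $n$ with $h_x$ on $B_{2/q}(x)$ gives
\begin{equation}\label{eqXi}
q^3\int_{B_{1/q}(x)}\Xi^2\le CD(x).
\end{equation}
We record two consequences of the definition of $\Xi$:
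\begin{gather}
n\times\partial_jn=qPe_j+O(\Xi),\label{eqCurrent}\\
\partial_i(n\times\partial_jn)-\partial_j(n\times\partial_in)=2\,\partial_in\times\partial_jn=2\omega_{ij}n,\qquad|\omega_{ij}|\le C(q\Xi+\Xi^2).\label{eqCurl}
\end{gather}
The bound on $\omega_{ij}$ holds because $(Pe_i)\times n$ and $(Pe_j)\times n$ are parallel when $P\in\mpp$.

\subsection{Compactness}

In this subsection and the next, $\Omega$ is a bounded, simply connected domain, $q\to\infty$ along a sequence, and $\mf_q(n_q)$ is bounded. Objects built from $n_q$ carry a subscript $q$.

\begin{proposition}\label{propCompact}
There are a subsequence and a field $N=\nabla\varphi\in H^1_{\rm loc}(\Omega;\sph)$ such that $P_q\to N\otimes N$ in $L^2_{\rm loc}$ and
\begin{equation}\label{eqEquid}
f(n_q)\wsto\langle f(\xi)\rangle\qquad\text{for all }f\in C(\sph).
\end{equation}
In particular $n_q$ converges to the layers $N$, and $N\cdot n_q\to0$ in $L^2$.
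\end{proposition}

\begin{proof}
By \eqref{eqXi}, $\Xi_q$ is bounded in $L^2_{\rm loc}$. So a subsequence of $P_q$ converges, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to a $\mpp$-valued map. We may write it as $N\otimes N$ with $N\in H^1_{\rm loc}$ \cite{BZ}. Since $P_qn_q\to0$ in $L^2_{\rm loc}$, we have $N\cdot n_q\to0$ in $L^2$.

For smooth $f$ we have $q^{-1}\partial_jf(n_q)=\nabla f(n_q)\cdot((P_qe_j)\times n_q)+O(\Xi_q/q)$, and the left side tends to zero in distributions. Hence
\[
\int\nabla f(n_q)\cdot\big(((N\otimes N)Y)\times n_q\big)\,dx\to0
\]
for every smooth compactly supported vector field $Y$, and by density for every $Y\in L^2$. Taking $Y$ to be a multiple of $N$ shows that any Young measure of $n_q$ is invariant under rotations about $N$. It is also supported on $N^\perp$. This proves \eqref{eqEquid}.

By \eqref{eqCurrent}, $q^{-1}n_q\times\partial_jn_q\to N_jN$ in $L^2_{\rm loc}$. By \eqref{eqCurl}, $2q^{-1}\omega_{ij}$ is the sum of a sequence $g_q$ bounded in $L^2_{\rm loc}$ and a sequence tending to zero in $L^1_{\rm loc}$. Therefore
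\[
g_qn_q\wto\partial_i(N_jN)-\partial_j(N_iN)\quad\text{in }L^2_{\rm loc}.
\]
Take the inner product with $N$. The left side tends to zero in $L^1_{\rm loc}$, and the right side becomes $\partial_iN_j-\partial_jN_i$. So $N$ is a gradient.
\end{proof}

\subsection{Liminf inequality}

We pass to a further subsequence along which $W_q\,dx$ converges weakly-$*$ to a measure $\mu$ on $\Omega$. Then $\mu(\Omega)\le\liminf\mf_q(n_q)$, and $D_q\,dx\wsto\mu$ locally in $\Omega$.

\begin{proposition}\label{propBending}
We have $\mu\ge\frac{K_{33}}{16}\big((\dv N)^2+2|\nabla N|^2\big)\,dx$. In particular $N\in\ma$.
\end{proposition}

\begin{proof}
Let $A=\nabla N$. Take a smooth symmetric matrix field $S$ and $0\le\chi\in C_c^\infty(\Omega)$, and put $g_q=n_q\cdot Sn_q$. Since $n_q\cdot\nabla(N\cdot n_q)=N\cdot b_q+n_q\cdot An_q$, an integration by parts gives
\[
\int\chi g_q\,N\cdot b_q=-\int\chi g_q\,n_q\cdot An_q-\int(N\cdot n_q)\dv(\chi g_qn_q).
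\]
The only derivatives of $n_q$ in $\dv(\chi g_qn_q)$ are $\dv n_q$ and $b_q$. This divergence is therefore bounded in $L^2$, and the last integral tends to zero.

Now $W_q\ge\frac12K_{33}(N\cdot b_q)^2\ge-K_{33}\big(g_qN\cdot b_q+\frac12g_q^2\big)$. By \eqref{eqEquid},
\[
\int\chi\,d\mu\ge K_{33}\int\chi\,\Big\langle(\xi\cdot S\xi)(\xi\cdot A\xi)-\tfrac12(\xi\cdot S\xi)^2\Big\rangle\,dx.
\]
Let $S\to A$ in $L^2_{\rm loc}$ and use \eqref{eqAverage}.
\end{proof}

If the layers are spheres, the director cannot be tangent to them everywhere. The next proposition measures the cost of this obstruction.

\begin{proposition}\label{propString}
Suppose that $\Omega$ is convex and $N=\pm\frac{x-a}{|x-a|}$ with $a\in\Omega$. Then there is a rectifiable curve $\Gamma$ from $a$ to $\partial\Omega$ such that, in $\Omega$,
\[
\mu\ge\frac{K_{33}}{2|x-a|^2}\,dx+c_*\mh^1|_\Gamma .
\]
\end{proposition}

\begin{proof}
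Let $\eta>0$ be a small constant, depending only on the Frank constants, and let
\[
\Sigma=\Big\{x\in\Omega\setminus\{a\}:\limsup_{r\to0}\mu(B_r(x))/r>\eta\Big\}.
\]
We claim that $\Sigma$ meets $\partial U$ whenever $U$ is open and $a\in U\Subset\Omega$. Suppose that it does not. Then $\partial U$ is covered by finitely many balls $B_{\rho_i}(x_i)$ with $B_{3\rho_i}(x_i)\Subset\Omega\setminus\{a\}$ and $\mu(B_{3\rho_i}(x_i))\le6\eta\rho_i$.

\emph{Step 1: choice of spheres.} We choose radii $r_i\in(\rho_i,2\rho_i)$ one at a time, each time passing to a subsequence. Write $B_i=B_{r_i}(x_i)$. We require that:
\begin{itemize}
\item the spheres $\partial B_i$ are in general position;
\item $P_q\to N\otimes N$ almost everywhere on $\partial B_i$, and $\int_{\partial B_i}D_q\le C\eta$;
\item the integrals of $D_q$ over the circles $\partial B_i\cap\partial B_j$ are bounded in $q$.
\end{itemize}
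By Sard's theorem and Fubini's theorem, general position and pointwise convergence hold for almost every choice of radius. For the two bounds, apply the coarea formula and Fatou's lemma to the integral over the new sphere plus a small multiple of the integrals over its intersections with the earlier spheres.

\emph{Step 2: the local axis.} By \eqref{eqHarnack}, $D_q\le C\eta q^2$ everywhere on $\partial B_i$ for large $q$. So by \eqref{eqPointwise} the largest eigenvalue of $P_q$ is simple there. It has a smooth unit eigenvector $N_q$ on $\partial B_i$, with
\[
|\nabla N_q|^2\le CD_q,\qquad\bar n_q\times N_q\neq0 .
\]
With a suitable choice of sign, and along a subsequence, $N_q\wto N$ in $H^1(\partial B_i)$. On each circle $N_q$ is bounded in $H^1$, and so converges to $N$ uniformly. In particular, for large $q$ the choices on different spheres agree along the circles.

\emph{Step 3: degrees.} Let $V=U\cup\bigcup_iB_i$. Its boundary is a closed Lipschitz surface made of the faces $F_i=\partial V\cap\partial B_i$. The field $N$ has degree $\pm1$ on $\partial V$. The field $N_q$ is continuous on $\partial V$ and has the nowhere vanishing orthogonal field $\bar n_q\times N_q$. It is therefore homotopic to $-N_q$, and has degree zero.

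Let $\mathfrak a$ be the area form of $\sph$. The geodesic homotopy from $N$ to $N_q$ along $\partial F_i$ sweeps out an area that tends to zero. Hence
\[
\int_{F_i}N_q^*\mathfrak a-\int_{F_i}N^*\mathfrak a\in4\pi\mathbb Z+o(1).
\]
The left side is at most $C\eta$ in modulus, so for small $\eta$ it tends to zero. Summing over $i$, we find that the two degrees agree. This contradiction proves the claim.

\emph{Step 4: the curve.} Fix $\delta>0$. By Vitali's covering lemma there are disjoint balls $B^k\subset\Omega$, with radii $r_k<\delta$ and $\mu(B^k)\ge\eta r_k$, whose fivefold enlargements cover $\Sigma$. Consider the component of $B_\delta(a)\cup\bigcup_k5B^k$ that contains $a$. Its boundary misses $\Sigma$, so by the claim it is not compactly contained in $\Omega$.

A finite chain of distinct enlarged balls therefore leads from $B_\delta(a)$ to within $\delta$ of $\partial\Omega$. The polygon $\Gamma_\delta$ through their centres, starting at $a$, has length at most $\delta+10\mu(\Omega)/\eta$. For $0\le\chi\in C_c(\Omega)$ it satisfies
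\[
\int_{\Gamma_\delta}\chi\,ds\le\frac{10}\eta\int\chi\,d\mu+o(1)\qquad\text{as }\delta\to0 .
\]
By the Arzel\`a--Ascoli theorem, a subsequence converges to a rectifiable curve $\Gamma$ from $a$ to $\partial\Omega$. Lower semicontinuity of weighted length gives $\mu\ge\frac\eta{10}\mh^1|_\Gamma$. This bound and that of Proposition \ref{propBending} are mutually singular, so they add.
\end{proof}

\subsection{Limsup inequality}

Now let $\Omega$ be bounded and convex. By Proposition \ref{propDichotomy}, every $N\in\ma$ is either locally Lipschitz, or equal to $\pm\frac{x-a}{|x-a|}$ for some $a\in\Omega$. We treat the two cases in turn.

\begin{proposition}\label{propRecovery}
If $N\in\ma$ is locally Lipschitz, there are fields $n_q$ converging to the layers $N$ with $\mf_q(n_q)\to\mf_\infty(N)$.
\end{proposition}

\begin{proof}
The convergence in question is metrisable, so we may use diagonal arguments. By a small dilation about an interior point, we may assume that $N=\nabla\varphi$ is Lipschitz on a neighbourhood $\Omega'$ of $\overline\Omega$.

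Since $\overline\Omega$ is contractible, there is a smooth vector field $f$ that is nowhere parallel to $N$ on $\overline\Omega$. Projecting $f$ on $N^\perp$ and normalising gives a Lipschitz frame $(f_1,f_2,N)$. Rotating this frame about $N$ by a smooth angle $\psi$ changes $\alpha$ to $\alpha+\nabla\psi$.

The functions $N\cdot\nabla\psi$ with $\psi\in C_c^\infty(\R^3)$ are dense in $L^2(\Omega)$. Indeed, if $g$ is orthogonal to all of them and is extended by zero, then $\dv(gN)=0$ in $\Omega'$. By Lemma \ref{lemRenorm}, $\dv(|g|N)=0$, and testing with $\varphi$ gives $\int|g|=0$. So we can choose $\psi$ to make $\|\alpha\cdot N\|_{L^2}$ as small as we wish.

Let $\varphi_q$ be a standard mollification of $\varphi$ at scale $\delta=q^{-2/3}$. The quantity $1-|\nabla\varphi_q|^2$ is the local variance of $N$, so it is $O(\delta^2)$. The normals $N_q=\nabla\varphi_q/|\nabla\varphi_q|$ converge to $N$ uniformly and in $H^1$, with $|\nabla N_q|\le C$ and $|\nabla^2N_q|\le C/\delta$. Build frames from $N_q$, $f$ and $\psi$ as above, and define $n_q$ by \eqref{eqAnsatz}.

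Since $q\delta\to\infty$, $q\delta^2\to0$ and $AN=0$, we have $\mathcal E\to0$ and $\gamma\to\alpha\cdot N$ in $L^2$. An integration by parts shows that $e^{ikq\varphi_q}\wsto0$ for each integer $k\ne0$. So $n_q$ converges to the layers $N$, and by Lemma \ref{lemAnsatz} and \eqref{eqAverage},
\[
\mf_q(n_q)\to\mf_\infty(N)+\tfrac12K_{22}\|\alpha\cdot N\|_{L^2}^2 .
\]
A diagonal argument concludes the proof.
\end{proof}

\begin{proposition}\label{propOnion}
Let $N=\frac{x-a}{|x-a|}$, with $a\in\Omega$ and $R=\dist(a,\partial\Omega)$. There are fields $n_q$ converging to the layers $N$ with
\[
\limsup\mf_q(n_q)\le\mf_\infty(N)+C_*R.
\]
If $\Omega=B_R(a)$, they can be chosen tangent to $\partial\Omega$.
\end{proposition}

\begin{proof}
Take $a=0$, and let $p\in\sph$ satisfy $Rp\in\partial\Omega$. Then $\Omega\subset\{x\cdot p<R\}$. Let $\rho(x)$ be the distance from $x$ to the half-line $\R_+p$.

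We use $\varphi=|x|$ and the $0$-homogeneous frame given by stereographic coordinates on $\sph\setminus\{p\}$. Then $\gamma=0$, $AN=0$, $t\cdot At=1/|x|$, $\Lambda\le C/\rho$ and $\mathcal E\le C/(q\rho^2)$. By Lemma \ref{lemAnsatz}, the field \eqref{eqAnsatz} has energy in $\{\rho>1/q\}$ at most
\[
\mf_\infty(N)+C\int_{\Omega\cap\{\rho>1/q\}}\frac1{q^2\rho^4}+\frac1{q\rho^2|x|}\,dx\le\mf_\infty(N)+CR+o(1).
\]

It remains to fill the tube $\{\rho<1/q\}$ and to meet the boundary condition. Put $\ell=1/q$ in general, and $\ell(x)=\min\{1/q,R-|x|\}$ for the ball. Let $\tilde n$ be given by \eqref{eqAnsatz} with $v$ multiplied by $q\ell\min\{1,q\rho\}$.

For the ball, $\tilde n=t$ is tangential on $\partial\Omega$. In the layer $\{R-|x|<1/q<\rho\}$ its energy density is $O(\rho^{-2})$, so this layer contributes $O(q^{-1}\log q)$.

Now let $u=\min\{1,\rho/\ell\}\,\tilde n$, which equals $\tilde n$ outside the tube. In the tube, $|\nabla u|\le C(q+1/\max\{\rho,\ell\})$, and so
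\[
\int_{\Omega\cap\{\rho<1/q\}}q^2+|\nabla u|^2\,dx\le CR+o(1).
\]
We restore unit length by the projection argument of \cite{HKL}. For $y\in B_{1/2}$ let $\pi_y$ be the radial projection from $y$ onto $\sph$. It fixes $\sph$, and $|\nabla(\pi_y\circ u)|\le C|\nabla u|/|u-y|$. Averaging over $y$, we find one for which $n_q=\pi_y\circ u$ lies in $H^1$ and obeys the last bound, with a larger constant. We have $n_q=\tilde n$ outside the tube and, for the ball, near each point of $\partial\Omega\setminus\{Rp\}$. As before, $n_q$ converges to the layers $N$.
\end{proof}

For $N\in\ma$, put $d(N)=0$ if $N$ is locally Lipschitz, and $d(N)=\dist(a,\partial\Omega)$ if $N=\pm\frac{x-a}{|x-a|}$ with $a\in\Omega$. Propositions \ref{propCompact}--\ref{propOnion} prove the following.

\begin{theorem}\label{thmGamma}
Let $\Omega\subset\R^3$ be open, bounded and convex, and let $q\to\infty$.
\begin{enumerate}
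\item[(i)] If $\mf_q(n_q)$ is bounded, a subsequence converges to layers $N\in\ma$.
\item[(ii)] If $n_q$ converges to the layers $N\in\ma$, then $\liminf\mf_q(n_q)\ge\mf_\infty(N)+c_*d(N)$.
\item[(iii)] For each $N\in\ma$ there are $n_q$ converging to the layers $N$ with $\limsup\mf_q(n_q)\le\mf_\infty(N)+C_*d(N)$.
\end{enumerate}
In particular, with respect to weak-$*$ convergence of $n\otimes n$, the $\Gamma$-limit of $\mf_q$ is $+\infty$ at all tensors not arising from $\ma$. It equals $\mf_\infty(N)$ at every $N\in\ma$ other than the concentric spheres with centre in $\Omega$.
\end{theorem}

\section{Droplets}\label{secDroplet}

Let $\Omega$ be a smooth, bounded, simply connected domain with connected boundary and unit normal $\nu$. It need not be convex. Define
\[
m_q=\inf\big\{\mf_q(n):n\in H^1(\Omega;\sph),\ n\cdot\nu=0\text{ on }\partial\Omega\big\}.
\]

\begin{theorem}\label{thmDroplet}
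If $\Omega$ is not a ball, then $m_q\to\infty$ as $q\to\infty$. If $\Omega=B_R(0)$, then
\[
(2\pi K_{33}+c_*)R\le\liminf_{q\to\infty}m_q\le\limsup_{q\to\infty}m_q\le(2\pi K_{33}+C_*)R .
\]
In that case every admissible sequence of bounded energy, and in particular every sequence of minimisers, converges to the layers $x/|x|$. Each weak-$*$ limit $\mu$ of its energy densities satisfies
\[
\mu\ge\frac{K_{33}}{2|x|^2}\,dx+c_*\mh^1|_\Gamma
\]
for some rectifiable curve $\Gamma$ from the centre to the surface.
\end{theorem}

\begin{proof}
Suppose that $n_q$ is admissible and has bounded energy along some sequence $q\to\infty$. By Propositions \ref{propCompact} and \ref{propBending}, a subsequence converges to layers $N=\nabla\varphi\in\ma$.

The anchoring condition gives, for every $Y\in C^\infty(\overline\Omega;\R^3)$,
\[
\int_\Omega(n_q\otimes n_q):\nabla Y=-\int_\Omega Y\cdot(n_q\dv n_q+b_q).
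\]
In the limit, $\big|\int_\Omega(I-N\otimes N):\nabla Y\big|\le C\|Y\|_{L^2(\Omega)}$. Since $N\in H^1(\Omega)$, we may integrate by parts again, and the boundary term is also bounded by $C\|Y\|_{L^2(\Omega)}$. It must therefore vanish, so $(I-N\otimes N)\nu=0$ on $\partial\Omega$. Hence $\varphi$ is constant on $\partial\Omega$, and we take $\varphi\in H^1_0(\Omega)$.

Let $A^\circ$ be the trace-free part of the curvature of the layers, defined in Lemma \ref{lemUmbilic}. That lemma gives $\dv(|A^\circ_{ij}|N)=0$. Testing with $\varphi$ yields
\[
\int_\Omega|A^\circ_{ij}|\,dx=\int_\Omega|A^\circ_{ij}|\,N\cdot\nabla\varphi\,dx=0 .
\]
By the same lemma, $\varphi$ is affine or equals $\pm|x-a|$ up to a constant. As $\varphi$ vanishes on $\partial\Omega$, the domain is a ball centred at $a$ and $N=\pm\frac{x-a}{|x-a|}$.

This proves the first assertion, and the convergence of the whole sequence in a ball. Since $\mf_\infty(x/|x|)=2\pi K_{33}R$, the rest follows from Propositions \ref{propString} and \ref{propOnion}.
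\end{proof}

\section{Thick cells and the moduli in standard form}\label{secCell}

We now choose units with $q=1$, and fix a flat torus $\mt$ and an angle $\beta$. Consider the cell $(L\mt)\times(0,L^2)$ as $L\to\infty$. This aspect ratio is the one at which the terms in \eqref{eqSmectic} balance. We impose the planar anchoring
\[
n=e_1\ \text{ at }z=0,\qquad n=(\cos(L^2+\beta),\sin(L^2+\beta),0)\ \text{ at }z=L^2 .
\]
Write $x=(LX,L^2Z)$, with $(X,Z)\in\mt\times(0,1)$, and
\[
\zeta_L(X,Z)=(n_1+in_2)e^{-iz}.
\]
Applied to functions of $(X,Z)$, the operators $\nabla$, $\dv$ and $\Delta$ act in $X$ only.

Let $\mathcal U$ be the set of $u\in H^1(\mt\times(0,1))$ with $\nabla^2u\in L^2$ that vanish at $Z=0$ and equal a constant in $\beta+2\pi\mathbb Z$ at $Z=1$. For such $u$ we have $\nabla u\in L^\infty_ZL^2_X\cap L^2_ZH^1_X\subset L^4$. So the functional
\[
\mathcal G(u)=\frac12\int_{\mt\times(0,1)}K_{22}\Big(\partial_Zu+\frac12|\nabla u|^2\Big)^2+\frac38K_{33}(\Delta u)^2\,dX\,dZ
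\]
is finite, and continuous in the norm $\|u\|_{H^1}+\|\nabla^2u\|_{L^2}$.

We extend $n$ above and below the cell by the helices with axis $e_3$ that match the anchoring. This costs no energy. Regarding $n$ as a periodic field on $\R^3$, we obtain from \eqref{eqXi} that
\[
\int_{(L\mt)\times\R}\Xi^2\,dx\le C\mf_1(n).
\]
We first show that the layers tilt by only $O(1/L)$ on average. Let $\Pi_0=e_3\otimes e_3$.

\begin{lemma}\label{lemTilt}
If $\mf_1(n)$ is bounded as $L\to\infty$, then $\int_{(L\mt)\times\R}|P-\Pi_0|^2\,dx\le CL^2$.
\end{lemma}

\begin{proof}
Let $S_k$ be the slab $\{kL<z<(k+2)L\}$ and put $\epsilon_k=L^{-1}\int_{S_k}\Xi^2$, so that $\sum_k\epsilon_k\le C/L$. By Poincar\'e's inequality there is $P_k\in\mpp$ such that the mean of $|P-P_k|^2$ over $S_k$ is at most $C\epsilon_k$. Let $y_k=|P_k-\Pi_0|$. Consecutive slabs overlap, so $|y_{k+1}-y_k|\le CL^{-1/2}$.

Let $p(z)\in\R^2$ be the horizontal average of $\big((n\times\partial_jn)_3\big)_{j=1,2}$, and let $p_k$ be its mean over $(kL,(k+1)L)$. By \eqref{eqCurrent}, $p_k$ is within $C\epsilon_k^{1/2}$ of the vector $((P_k)_{31},(P_k)_{32})$. This vector has length at least $y_k/2$ when $y_k\le1$. So
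\begin{equation}\label{eqYk}
y_k\le2|p_k|+C\epsilon_k^{1/2}\qquad\text{if }y_k\le1.
\end{equation}

By \eqref{eqCurl}, $p_j'$ is the horizontal average of $2\omega_{3j}n_3$. Since $|n_3|\le\min\{1,|P-\Pi_0|+\Xi\}$, we have $|\omega_{3j}n_3|\le C(|P-\Pi_0|\,\Xi+\Xi^2)$. Integrating over $S_k$ gives
\[
|p_{k+1}-p_k|\le C\big(y_k\epsilon_k^{1/2}+\epsilon_k\big).
\]
As long as $y_k\le1$, this and \eqref{eqYk} give $|p_{k+1}|\le(1+C\epsilon_k^{1/2})|p_k|+C\epsilon_k$.

We start at $k=-3$, where $p_k=0$ and we may take $y_k=0$. By the Cauchy--Schwarz inequality, $\sum_{-3\le k\le L}\epsilon_k^{1/2}\le C$. So $|p_k|\le C/L$ and
\[
y_k\le C\big(L^{-1}+\epsilon_k^{1/2}\big)\le CL^{-1/2}.
\]
For large $L$ this implies $y_{k+1}\le1$, so by induction the bounds hold for all $k\le L$. Outside these slabs $P=\Pi_0$. The integral is therefore at most $CL^3\sum_{-3\le k\le L}(L^{-2}+\epsilon_k)\le CL^2$.
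\end{proof}

\begin{theorem}\label{thmCell}
The energies $\mf_1$ of the cells $\Gamma$-converge to $\mathcal G$ as $L\to\infty$, in the following sense.
\begin{enumerate}
\item[(i)] If $\mf_1(n_L)$ is bounded, then along a subsequence $\zeta_L\to e^{iu}$ in $L^2$ for some $u\in\mathcal U$. Along any such subsequence, $\liminf\mf_1(n_L)\ge\mathcal G(u)$.
\item[(ii)] For each $u\in\mathcal U$ there are admissible $n_L$ with $\zeta_L\to e^{iu}$ in $L^2$ and $\mf_1(n_L)\to\mathcal G(u)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We work on $\mt\times(-1,2)$, and all norms and integrals refer to the variables $(X,Z)$. Since $dx=L^4\,dX\,dZ$, the fields $L^2\dv_xn$, $L^2\tau$ and $L^2b$ are bounded in $L^2$. Lemma \ref{lemTilt} and the definition of $\Xi$ show that $Ln_3$ and $\nabla\zeta_L$ are bounded in $L^2$.

\emph{Step 1: compactness.} Let $\partial=\partial_{X_1}+i\partial_{X_2}$ and $\bar\partial=\partial_{X_1}-i\partial_{X_2}$. In components, the identity $\tau=\curl n+n$ reads
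\begin{equation}\label{eqComponents}
i\partial_Z\zeta_L=f_L+ie^{-iz}\partial(Ln_3),\qquad Ln_3=-\im(e^{iz}\bar\partial\zeta_L)+L\tau_3,
\end{equation}
where $f_L=L^2e^{-iz}(\tau_1+i\tau_2)$. So $\partial_Z\zeta_L$ is bounded in $L^2_ZH^{-1}_X$. By the Aubin--Lions lemma, along a subsequence $\zeta_L\to\zeta$ in $L^2$ and $f_L\wto f$. We have $|\zeta|=1$, with $\zeta=1$ for $Z<0$ and $\zeta=e^{i\beta}$ for $Z>1$.

For each integer $k\ne0$ we have $e^{ikz}\zeta_L\wto0$, and hence
\begin{equation}\label{eqOsc}
e^{ikz}\nabla\zeta_L\wto0\quad\text{in }L^2 .
\end{equation}
Since $L\tau_3\to0$, the second equation in \eqref{eqComponents} gives $e^{-iz}Ln_3\wto\frac i2\bar\partial\zeta$. The first then becomes
\begin{equation}\label{eqSchrodinger}
i\partial_Z\zeta+\tfrac12\Delta\zeta=f\in L^2 .
\end{equation}

\emph{Step 2: twist and bend.} The twist term satisfies
\begin{equation}\label{eqTwist}
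L^2n\cdot\tau=\re(\bar\zeta_Lf_L)+L^2n_3\tau_3\wto\re(\bar\zeta f)\quad\text{in }L^2.
\end{equation}

For the bend, let $v=\im(\bar\zeta\nabla\zeta)$, so that $\nabla\zeta=i\zeta v$. For almost every $Z$, the map $\zeta(\cdot,Z)$ has local $H^1$ phases \cite{BeZ}, so $v$ is curl-free in $X$. Let $S$ be a smooth, compactly supported field of symmetric $2\times2$ matrices. Put $n'=(n_1,n_2)$ and $g=n'\cdot Sn'$. Since $b_3=n\cdot\nabla_xn_3$,
\[
\int g\,L^2b_3=-\int(Ln_3)\,L\dv_x(gn),\qquad L\dv_x(gn)=n'\cdot\big((n'\cdot\nabla)S\big)n'+o(1)\ \text{ in }L^2 .
\]
In the cubic expression we may replace $n'$ by the unit vector $t=\zeta e^{iz}$, at the cost of another $o(1)$ in $L^2$. The result is a trigonometric polynomial in $z$ with fixed bounded coefficients. By \eqref{eqComponents} and \eqref{eqOsc}, we may then replace $Ln_3$ by $-\im(e^{iz}\bar\partial\zeta)=-t\cdot v$. With $\langle\cdot\rangle$ now the average over $\xi\in\mathbb S^1$, we obtain
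\[
\int g\,L^2b_3\to\int\Big\langle(\xi\cdot v)\;\xi\cdot\big((\xi\cdot\nabla)S\big)\xi\Big\rangle,\qquad\int g^2\to\int\big\langle(\xi\cdot S\xi)^2\big\rangle .
\]
The first limit is the distribution $-\nabla v$ applied to $\frac18((\tr S)I+2S)$, and it is bounded by $C\|S\|_{L^2}$. As $\nabla v$ is symmetric, it follows that $\nabla v\in L^2$. Letting $S\to\nabla v$ as in Proposition \ref{propBending} gives
\begin{equation}\label{eqBend}
\liminf\int(L^2b_3)^2\ge\frac18\int(\dv v)^2+2|\nabla v|^2=\frac38\int(\dv v)^2,
\end{equation}
where the equality holds because $v$ is periodic and curl-free.

\emph{Step 3: the phase.} In this step norms are taken over $\mt$ at fixed $Z$. We have $\Delta\zeta=\zeta(i\dv v-|v|^2)$. Ladyzhenskaya's inequality $\|v\|_{L^4}^2\le C\|v\|_{L^2}\|v\|_{H^1}$ gives
\begin{equation}\label{eqLady}
\|\Delta\zeta\|_{L^2}\le\sigma(Z)\big(1+\|\nabla\zeta\|_{L^2}\big),\qquad\sigma=C(1+\|v\|_{H^1})\in L^2(-1,2).
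\end{equation}
Let $\zeta^\lambda$ be the part of $\zeta$ with frequencies at most $\lambda$ in $X$, and let $y=\|\nabla\zeta^\lambda\|_{L^2}$. Then $\|\nabla\zeta\|_{L^2}\le y+\lambda^{-1}\|\Delta\zeta\|_{L^2}$.

If $\sigma\le\lambda/2$, this and \eqref{eqLady} give $\|\Delta\zeta\|_{L^2}\le2\sigma(1+y)$. Otherwise $\|\Delta\zeta^\lambda\|_{L^2}\le\lambda y\le2\sigma y$. In both cases \eqref{eqSchrodinger} yields
\[
(y^2)'\le2\|f\|_{L^2}\|\Delta\zeta^\lambda\|_{L^2}\le4\sigma\|f\|_{L^2}(1+y).
\]
As $y=0$ for $Z<0$, Gr\"onwall's inequality bounds $y$ uniformly in $\lambda$ and $Z$. By \eqref{eqLady} and \eqref{eqSchrodinger}, $\Delta\zeta$ and $\partial_Z\zeta$ are square integrable on $\mt\times(-1,2)$.

Thus $\zeta$ is a circle-valued $H^1$ map, and on $\R^2\times(-1,2)$ it has a phase $u\in H^1_{\rm loc}$ \cite{BeZ}. We choose $u=0$ for $Z<0$. Then $u$ is periodic, $\nabla u=v$, and $u\in\mathcal U$. By \eqref{eqSchrodinger},
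\[
\re(\bar\zeta f)=-\partial_Zu-\tfrac12|\nabla u|^2.
\]
Part (i) now follows from \eqref{eqTwist} and \eqref{eqBend}.

\emph{Step 4: recovery.} Smooth functions that are constant near $Z=0$ and $Z=1$ are dense in $\mathcal U$. To see this, extend $u$ by its boundary values, compress slightly in $Z$, and mollify. So we may assume that $u$ is such a function.

Apply \eqref{eqAnsatz} with $\varphi=z+u(X,Z)$, and with the frame obtained from the standard basis by the least rotation taking $e_3$ to $N$. Near the plates $n$ is an exact helix, and it satisfies the anchoring conditions. Moreover $\alpha$ and $\mathcal E$ are $O(L^{-3})$, and
\[
L^2\gamma=\partial_Zu+\tfrac12|\nabla u|^2+O(L^{-1}),\qquad L^2\,t\cdot At=t'\cdot(\nabla^2u)t'+O(L^{-1}),
\]
where $t'=(\cos\varphi,\sin\varphi)$. Clearly $\zeta_L\to e^{iu}$. Lemma \ref{lemAnsatz} and averaging in $z$ give $\mf_1(n_L)\to\mathcal G(u)$.
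\end{proof}

Restoring units, the layer displacement is $U=u/q$ and the density of $\mathcal G$ becomes \eqref{eqSmectic}. In particular the splay constant enters neither modulus. If $q=h\rho_D$, with $\rho_D$ the dopant density and $h$ the helical twisting power computed in \cite{taylor}, then
\[
B=K_{22}h^2\rho_D^2,\qquad K=\tfrac38K_{33}.
\]

\section{Conclusions}

We have shown that a cholesteric of short pitch and bounded energy is layered, and that its layers obey the theory of de Gennes and Lubensky, both for finite curvature and in the nonlinear smectic regime. For droplets this yields the concentric layers and the centre-to-surface defect of Frank and Pryce, and it singles out the ball.

Two points are left open. First, the bounds $c_*$ and $C_*$ on the tension of the line defect do not match. We have not determined this tension, nor shown that the line is a straight radius. Secondly, the passage from molecules to layers is made in two steps, the limit of \cite{taylor} followed by $q\to\infty$. We have not treated the mean-field model at fixed dopant concentration directly.

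\appendix
\section{Parallel layers with square integrable curvature}\label{appEikonal}

Let $N=\nabla\varphi\in H^1_{\rm loc}(\Omega;\sph)$. Write $A=\nabla N$, $\Pi=I-N\otimes N$ and $H=\tr A$, and let $\kappa=\frac12(H^2-|A|^2)$ be the Gaussian curvature.

\begin{lemma}\label{lemRenorm}
If $g\in L^2_{\rm loc}$ and $\dv(gN)=0$, then $\dv(|g|N)=0$.
\end{lemma}

\begin{proof}
The commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL} states that, for $N\in H^1_{\rm loc}$ and $g\in L^2_{\rm loc}$, mollification satisfies $N\cdot\nabla g_\delta-(N\cdot\nabla g)_\delta\to0$ in $L^1_{\rm loc}$. So $\dv(g_\delta N)\to0$ in $L^1_{\rm loc}$. For $\Phi(s)=\sqrt{s^2+\eta^2}$,
\[
\dv(\Phi(g_\delta)N)=\Phi'(g_\delta)\dv(g_\delta N)+\big(\Phi(g_\delta)-g_\delta\Phi'(g_\delta)\big)H .
\]
The last bracket is at most $\eta$ in modulus. Let $\delta\to0$ and then $\eta\to0$.
\end{proof}

\begin{lemma}\label{lemUmbilic}
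Let $A^\circ=A-\frac12H\Pi$. Then $\dv(|A^\circ_{ij}|N)=0$ for all $i,j$. If $A^\circ=0$ on a connected open set, then $\varphi$ is affine there, or equals $\pm|x-a|$ up to a constant for some $a\in\R^3$.
\end{lemma}

\begin{proof}
The identity
\[
\partial_k(N_k\partial_jN_i)-\partial_j(N_k\partial_kN_i)=\partial_kN_k\,\partial_jN_i-\partial_jN_k\,\partial_kN_i
\]
extends from smooth maps to $H^1$ maps. Since $AN=0$, it gives $\dv(A_{ij}N)=(HA-A^2)_{ij}=\kappa\Pi_{ij}$, by the Cayley--Hamilton theorem on $N^\perp$. Taking the trace, $\dv(HN)=2\kappa$. As $\Pi\in H^1_{\rm loc}\cap L^\infty$ and $(N\cdot\nabla)\Pi=0$, the product rule gives $\dv(H\Pi_{ij}N)=2\kappa\Pi_{ij}$. Hence $\dv(A_{ij}^\circ N)=0$, and Lemma \ref{lemRenorm} applies.

Now suppose that $A=\lambda\Pi$. Then $\dv(\lambda N)=\lambda^2$. As $A$ is a Hessian, $\dv A=\nabla H$, which reads
\[
\nabla\lambda=-\dv(\lambda N\otimes N)=-\lambda^2N .
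\]
So $Y=(\lambda x-N,\lambda)\in\R^4$ belongs to $W^{1,1}_{\rm loc}$ and satisfies $\partial_jY=-\lambda N_jY$. Since $|N|=1$, it is locally bounded away from zero. Hence $Y/|Y|$ is constant. If its last component vanishes, then $\lambda=0$ and $N$ is constant. Otherwise $\lambda$ has a fixed sign and $N=\lambda(x-a)$ for some $a$.
\end{proof}

The next result is related to the theorem of Caffarelli and Crandall \cite{CC} on solutions that are differentiable outside a small set; see also \cite{ignat}. Here the exceptional set is not known in advance to be closed.

\begin{proposition}\label{propDichotomy}
If $\Omega$ is convex, then $N$ is locally Lipschitz, or $N=\pm\frac{x-a}{|x-a|}$ in $\Omega$ for some $a\in\Omega$.
\end{proposition}

\begin{proof}
The set $E$ of points $x$ with $\limsup_{r\to0}r^{-1}\int_{B_r(x)}|A|^2>0$ has $\mh^1(E)=0$ \cite[Section 2.4.3]{EG}. So almost every sphere with a given centre misses $E$.

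If $x\notin E$, Poincar\'e's inequality and the Lipschitz bound on $\varphi$ show that on $B_r(x)$ the function $\varphi$ is uniformly within $o(r)$ of an affine function of slope one. Therefore
\begin{equation}\label{eqSlope}
\max_{\overline B_r(x)}\pm(\varphi-\varphi(x))=r-o(r)\qquad\text{for }x\notin E.
\end{equation}
In particular, all local extrema of $\varphi$ lie in $E$.

Suppose first that $\varphi$ has a local extremum at $a$, say a minimum. Choose a small sphere $\partial B_r(a)$ that misses $E$. It contains no local minimum, so $s=\min_{\partial B_r(a)}\varphi$ exceeds $\varphi(a)$. Testing $\dv(|A^\circ_{ij}|N)=0$ with $(s-\varphi)_+\mathbf 1_{B_r(a)}$ shows that $A^\circ=0$ near $a$. By Lemma \ref{lemUmbilic}, $N$ equals $e=\frac{x-a}{|x-a|}$ near $a$.

Along almost every ray from $a$, the field $N$ is absolutely continuous and $\partial_rN=Ae=A(e-N)$. Gr\"onwall's inequality gives $N=e$ on the whole of the ray within $\Omega$. By convexity, $N=e$ in $\Omega$.

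Suppose now that there is no local extremum. Fix $x_0$, and for $r<\dist(x_0,\partial\Omega)$ let $g(r)=\max_{\overline B_r(x_0)}\varphi$. The maximum is attained on the sphere, so for almost every $r$ it is attained outside $E$. By \eqref{eqSlope}, the Lipschitz function $g$ has $g'=1$ almost everywhere. The same argument applies to $-\varphi$.

There are therefore points $y_\pm\in\partial B_r(x_0)$ with $\varphi(y_\pm)=\varphi(x_0)\pm r$. Then
\[
\varphi(y_+)-|x-y_+|\le\varphi(x)\le\varphi(y_-)+|x-y_-|,
\]
with equality at $x_0$. So at every point $\varphi$ is touched from both sides by smooth functions with Hessian $O(1/r)$. Hence $\varphi\in C^{1,1}_{\rm loc}$.
\end{proof}

\end{document}
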